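\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,mathrsfs,dsfont}
\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\newenvironment{exa}{\begin{example}\rm}{\end{example}}
\newenvironment{prf}{\noindent{\it Proof:}}{\hfill$\Box$\medskip}
\newcommand\ad{\mathrm{ad}} \newcommand\hgt{\mathrm{ht}}
\newcommand\p{\partial} \newcommand\Ld{\Lambda} \newcommand\ld{\lambda}
\newcommand\al{\alpha} \newcommand\ka{\kappa} \newcommand\ve{\varepsilon}
\newcommand\Om{\Omega} \newcommand\om{\omega}
\newcommand\fg{\mathfrak{g}} \newcommand\fa{\mathfrak{a}}
\newcommand\mG{\mathcal{G}} \newcommand\mH{\mathcal{H}} \newcommand\mN{\mathcal{N}}
\newcommand\sL{\mathscr{L}} \newcommand\sB{\mathscr{B}}
\newcommand\C{\mathbb{C}} \newcommand\Z{\mathbb{Z}}
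\newcommand\bt{\mathbf{t}} \newcommand\bu{\mathbf{u}} \newcommand\rs{\mathbf{s}}
\newcommand\one{\mathds{1}}

\begin{document}
\title{Painlev\'e Property and Growth of Tau Functions for Similarity Reductions of Drinfeld-Sokolov Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Painlev\'e property for the similarity reductions of the Drinfeld-Sokolov hierarchy of an arbitrary affine Kac-Moody algebra. When the level $\ka$ of the reduction is at least two, the fundamental tau functions are entire in $x$, of order at most $2\ka/(\ka-1)$, and they obey a sharp estimate in all times of degree less than $\ka$. The same bound holds for every local holomorphic solution of a flow of level $\ka$. The multiplicities of the zeros are given by elements of the affine Weyl group. As applications, we show that the tau function of any local holomorphic solution of the KdV equation has order at most three, and we prove Shimomura's conjecture on the order of the solutions of the first Painlev\'e hierarchy.
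\end{abstract}

\tableofcontents

\section{Introduction}

The hierarchies of Drinfeld and Sokolov \cite{DS,dGHM} are a principal source of higher analogues of the Painlev\'e equations. Liu, Wu and Zhang \cite{LWZ} gave a uniform construction of such analogues. For every affine Kac-Moody algebra they imposed a Virasoro constraint on the tau cover of the hierarchy, solved it in formal power series, and reduced it to a system of ODEs with a Lax pair and an affine Weyl group of symmetries. Their construction contains the systems of Noumi and Yamada \cite{NY}. These ODEs are said in \cite{LWZ} to be of Painlev\'e type, and one of them is checked there by the Painlev\'e test, but the global behaviour of their solutions is not studied.

In this paper we prove that all these systems have the Painlev\'e property. We also bound the growth of their solutions and describe their poles.

Let $\fg$ be an affine Kac-Moody algebra of type $X^{(r)}_{\ell'}$ and rank $\ell$, with Coxeter number $h$ and principal scaling element $d$. Let $J_+$ be its set of positive exponents, counted with multiplicity, and let $\Ld_j$ be the generators of its principal Heisenberg subalgebra. Fix a gradation $\rs=(s_0,\dots,s_\ell)\le\one$ and put $I=\{i\mid s_i=1\}$. By \cite[Theorem~3.11]{LWZ}, the tau cover of the hierarchy associated to $(\fg,\rs,\one)$ is the system
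\begin{equation}\label{cover}
\sum_{m\ge0}\frac{(\ad_V)^m}{(m+1)!}\frac{\p V}{\p t_j}=\left(e^{\ad_V}\Ld_j\right)_{<0},\quad j\in J_+ ,
\end{equation}
where $V$ takes values in the negative part $\fg_{<0}$ of the gradation $\rs$. The unknown functions $\bu=(u_1,\dots,u_\ell)$ of the hierarchy and the derivatives $\om_j=\p\log\tau^\rs/\p t_j$ of its tau function are polynomials in the components of $V$. We write $x=t_1$. The function $\tau^\rs$ is a product of positive rational powers of the \emph{fundamental tau functions} $\tau_i$, $i\in I$; see Lemma~\ref{lem-Phi}.

Given finitely many constants $b_j$, put
\begin{equation}\label{Z}
Z=\sum_{j\in J_+}a_j\Ld_j,\qquad a_j=rh\,b_j .
\end{equation}
The \emph{similarity equation} requires the zeroth Virasoro symmetry to coincide with $\sum b_j\,\p/\p t_j$ on $V$. In other words (see the proofs of Theorems~4.7 and 5.1 of \cite{LWZ}),
\begin{equation}\label{sim}
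\Big(e^{\ad_V}\Big(-d+Z-\sum_{j\in J_+}jt_j\Ld_j\Big)+d\Big)_{<0}=0 .
\end{equation}
For $\rs=\one$ the associated ODEs are given by the Lax equation
\begin{equation}\label{Lax}
[\p_x+\Ld_1+Q,\,-d+M]=0,\qquad M=\left(e^{\ad_{U(Q)}}(Z-x\Ld_1)\right)_{\ge0},
\end{equation}
with $U(Q)$ recalled in Subsection~\ref{sec-lift}. In the variables $\theta_i=\al_i(Q)$ this is the system $\varphi_i'+\theta_i\varphi_i+\chi_i=0$ of \cite[Theorem~5.5]{LWZ}.

Our results are governed by one integer. In the principal realization of $\fg$ one has $\Ld_j=z^j\ld_j$, where the $\ld_j$ lie in a Cartan subalgebra $\fa$ of a simple Lie algebra $\mG$. We define the \emph{level} of $Z$ by
\begin{equation}\label{level}
\ka(Z)=\min_\gamma\deg q_\gamma,\qquad q_\gamma(z)=\sum_j a_j\gamma(\ld_j)z^j ,
\end{equation}
where $\gamma$ runs over the roots of $(\mG,\fa)$ and $\deg0=0$. If the degree $p$ of $Z$ is prime to $rh$, then $\ka(Z)=p$. We denote by $T(\varrho,f)$ the Nevanlinna characteristic of $f$.

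\begin{thm}\label{thm-main}
Let $\fg$, $\rs\le\one$ and $Z$ be arbitrary, and put $\ka=\ka(Z)$. In (i) and (ii), let $V$ be a formal power series solution of \eqref{cover} and \eqref{sim}.
\begin{itemize}
\item[(i)] If $\ka\ge2$, the restrictions of the $\tau_i$ to $\{t_j=0\mid j\ge\ka\}$ converge to entire functions, and for some constant $C$
\begin{equation}\label{bound}
|\tau_i(\bt)|\le C\exp\Big(C\sum_{j<\ka}|t_j|^{\frac{2\ka}{\ka-j}}\Big).
\end{equation}
The restrictions of $u_1,\dots,u_\ell$ and of all $\om_j$ are meromorphic. On the $x$-axis each of these functions $f$ satisfies
\begin{equation}\label{Nev}
T(\varrho,f)=O\big(\varrho^{\frac{2\ka}{\ka-1}}\big).
\end{equation}
\item[(ii)] If $\ka=1$, the restrictions of the $\tau_i$ to the $x$-axis converge and extend holomorphically to the universal cover of $\C\setminus\{a_1\}$. The functions $u_1,\dots,u_\ell$ and $\om_j$ are meromorphic there.
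\item[(iii)] The system \eqref{Lax} has the Painlev\'e property. If $\ka\ge2$, every germ of a holomorphic solution extends meromorphically to $\C$ and satisfies \eqref{Nev}. If $\ka\le1$, every such germ at a point $x_0\ne a_1$ extends meromorphically to the universal cover of $\C\setminus\{a_1\}$.
\end{itemize}
\end{thm}

For untwisted $\fg$ and every $\ka>h$ prime to $h$, the numerator $2\ka$ in \eqref{bound} cannot be lowered (Proposition~\ref{prp-sharp}). The estimate also holds without any Virasoro constraint, as soon as the solution is holomorphic along one flow.

\begin{thm}\label{thm-flow}
Let $\ka=\ka(Z)\ge2$. Let $\bu(x,t)$ be holomorphic near $(0,0)$ and solve the flow $\p/\p t=\sum a_j\,\p/\p t_j$ of the hierarchy associated to $(\fg,\rs,\one)$. Then $\bu(x,0)$ is the initial value of a formal solution of \eqref{cover} for which all conclusions of Theorem~\ref{thm-main}(i) hold. In particular, $\bu(x,0)$ extends meromorphically to $\C$ and satisfies \eqref{Nev}.
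\end{thm}

The affine Weyl group $\mathcal{W}$, which acts in \cite{LWZ} by B\"acklund transformations, also labels the movable singularities. Let $\varpi_i$ be the fundamental weights, and let $\hgt$ be the height function on the root lattice.

\begin{thm}\label{thm-zero}
In the setting of Theorem~\ref{thm-main} or \ref{thm-flow}, regard the $\tau_i$ as functions of $x$. For every point $x_1$ of their domain there is $w\in\mathcal{W}$ such that
\[
\mathrm{ord}_{x_1}\tau_i=\hgt(\varpi_i-w\varpi_i),\quad i\in I.
\]
If $\rs=\one$, then
\[
\theta_j=\frac{\hgt(w\al_j)-1}{x-x_1}+O(1),\quad j=0,\dots,\ell .
\]
If $\rs=\one$ and \eqref{sim} holds, then moreover $w^{-1}\beta>0$ for every root $\beta$ of $\fg$ that occurs in the highest homogeneous part of $Z-x_1\Ld_1$.
\end{thm}

Already for $\fg=A_1^{(1)}$ we obtain the following.

\begin{cor}\label{cor-A1}
(i) For fixed $t$, any local holomorphic solution of $u_t=\frac32uu'+\frac14u'''$ equals $2(\log\tau)''$, where $\tau$ is entire and $|\tau(x)|\le Ce^{C|x|^3}$.

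(ii) Every solution of the equation of order $2\nu$ in the first Painlev\'e hierarchy is a meromorphic function of order exactly $(2\nu+3)/(\nu+1)$.
\end{cor}

Let us compare these statements with earlier work. Miwa \cite{Mi} and Malgrange \cite{Ma} proved the Painlev\'e property for isomonodromic deformations whose leading coefficients have distinct eigenvalues. The work closest to ours is that of Domrin \cite{Do1,Do2,Do3}. For soliton equations of parabolic type, KdV among them, he showed that local holomorphic solutions have Gevrey scattering data, extend meromorphically in $x$, and have entire tau functions. With Shumkin and Suleimanov he deduced the meromorphy of the solutions of many equations of Painlev\'e type \cite{DSS1,DSS2}. The idea of pairing a divergent Gevrey dressing with an entire exponential is Domrin's, and the existence of the extensions in Corollary~\ref{cor-A1} is known from these papers. Our qualitative statements cover all affine types, and they allow the leading coefficient of $Z$ to be non-regular.

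The main new point is the growth estimate. The upper bounds $5/2$, $3$ and $4$ for the orders of the solutions of P1, P2 and P4 are due to Shimomura \cite{Sh1} and Steinmetz \cite{St}; they are the cases $\ka=5,3,2$ of \eqref{Nev}. For the higher equations we are aware only of lower bounds \cite{Sh2,Sa}. In particular, Shimomura \cite{Sh2} proved the lower bound in Corollary~\ref{cor-A1}(ii) and conjectured that it is the exact order. The possible order of the KdV tau function is discussed in \cite{Do3}; to our knowledge the bound $3$ has not been proved before. Descriptions of singularities by Birkhoff strata or Weyl group elements, as in Theorem~\ref{thm-zero}, are known for the KP and Gelfand-Dickey hierarchies \cite{SW,AvM} and for Miura opers \cite{Fr}.

Section~2 expresses the tau cover through highest weight modules. Section~3 contains the Gevrey estimates for $V$. In Section~4 we estimate the action of $\fg$ on a weighted wedge space and prove Theorems~\ref{thm-main} and \ref{thm-flow}. Theorem~\ref{thm-zero} is proved in Section~5. Section~6 treats sharpness, Corollary~\ref{cor-A1} and examples, and Section~7 lists what remains open.

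\section{Preliminaries}

We use the notation of \cite{LWZ}, and refer to \cite{Kac} for the standard facts on Kac-Moody algebras.

\subsection{The principal realization and the level}

The algebra $\fg$ is generated by $e_i,f_i,\al_i^\vee$ $(0\le i\le\ell)$, with $\al_j(\al_i^\vee)=a_{ij}$. Its centre is $\C c$, its Kac labels and dual Kac labels are $k_i$ and $k_i^\vee$, and $\Ld_1$ is a nonzero multiple of $\sum e_i$. Superscripts refer to the principal gradation and subscripts to the gradation $\rs$. Thus $\fg^{<0}=\mN\oplus\fg_{<0}$, where $\mN$ is generated by the $f_i$ with $i\notin I$. We allow infinite sums in the negative direction. Products of exponentials of elements of $\fg^{<0}$ are defined by the Baker-Campbell-Hausdorff formula. Each such exponential factors uniquely as $e^Ne^V$ with $N\in\mN$ and $V\in\fg_{<0}$.

The principal realization is
\[
\bar\fg:=\fg/\C c=\bigoplus_{k\in\Z}z^k\mG_{k\bmod rh},\qquad d=z\p_z .
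\]
The element $\ld_1$ is regular semisimple with centralizer $\fa$. The principal Heisenberg subalgebra $\mH$ consists, modulo $c$, of the elements with coefficients in $\fa$, and none of them has degree zero \cite[Chapter~14]{Kac}. We write $\fa^\perp$ for the sum of the root spaces of $(\mG,\fa)$.

Since $\ld_1$ is regular, there are two possibilities. If $\ka(Z)\ge2$, then $\ka(Z-x\Ld_1)=\ka(Z)$ for all $x$. If $\ka(Z)\le1$, then $\ka(Z-x\Ld_1)$ equals $1$ for $x\ne a_1$ and $0$ for $x=a_1$.

\begin{lem}\label{lem-level}
Let $p\in J_+$. If $p$ is prime to $rh$, then $\ld_p$ is regular, and $\ka(Z)=p$ for every $Z$ of degree $p$. If $r=1$ and $p$ is not prime to $h$, then $\ld_p$ is not regular.
\end{lem}
\begin{prf}
Let $\zeta=e^{2\pi\sqrt{-1}/rh}$, and let $\sigma$ act on $\mG_k$ by $\zeta^k$. It preserves $\fa$ and the rational span of the coroots. Its $\zeta$-eigenspace in $\fa$ is the line $\C\ld_1$. Applying the Galois automorphism $\zeta\mapsto\zeta^p$, we see that the $\zeta^p$-eigenspace is also a line on which no root vanishes.

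If $r=1$, then $\sigma$ acts on $\fa$ as a Coxeter element. When $\gcd(p,h)>1$, the vector $\ld_p$ is fixed by the nontrivial Weyl group element $\sigma^{h/\gcd(p,h)}$, so it is not regular.
\end{prf}

\subsection{Fundamental tau functions}

The flows \eqref{cover} commute \cite[Lemma~3.8]{LWZ}, and they express each component of $\p V/\p t_j$ as a polynomial in the components of $V$. Hence every $V(0)\in\fg_{<0}$ determines a unique formal solution. Put
\[
\Xi=\sum_{j\in J_+}t_j\Ld_j,\qquad A_j=e^{\ad_V}\Ld_j .
\]
For an element or derivation $Y$ of $\fg$ that does not depend on $\bt$, \eqref{cover} gives
\begin{equation}\label{prop}
\frac{\p}{\p t_j}\,e^{\ad_V}e^{-\ad_\Xi}Y=-\left[(A_j)_{\ge0},\,e^{\ad_V}e^{-\ad_\Xi}Y\right].
\end{equation}
Take $Y=-d+Z$, so that $e^{-\ad_\Xi}Y=-d+Z-\sum jt_j\Ld_j$. Since $d$ normalizes $\fg_{\ge0}$, induction on the order in $\bt$ shows that \eqref{sim} holds as soon as it holds at $\bt=0$.

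Let $L(\varpi_i)$ be the irreducible module with highest weight vector $v_i$. We grade it by the principal degree, with $\deg v_i=0$, and complete it in the negative direction. A \emph{component} of a vector is a coordinate in a fixed basis of weight vectors. Following \cite{KW,HM}, we put
\begin{equation}\label{Phi}
\Phi_i(\bt)=e^{-\Xi}e^{-V(0)}v_i,\quad i\in I,
\end{equation}
and let $\tau_i(\bt)$ be the coefficient of $v_i$ in $\Phi_i$. These are formal power series with $\tau_i(0)=1$ and $\p\Phi_i/\p t_j=-\Ld_j\Phi_i$.

\begin{lem}\label{lem-Phi}
With $h^\rs=\sum k_is_i$, we have
\begin{equation}\label{PhiV}
\Phi_i=\tau_i\,e^{-V}v_i,\qquad \log\tau^\rs=\sum_{i\in I}\frac{k_i}{k_i^\vee h^\rs}\log\tau_i+\mathrm{const}.
\end{equation}
Every component of $V$ is a universal polynomial in the components of the vectors $\Phi_i/\tau_i$. If $\rs=\one$, then
\begin{equation}\label{theta}
\theta_j=-\sum_{i=0}^\ell a_{ij}\,(\log\tau_i)' .
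\end{equation}
\end{lem}
\begin{prf}
For $i\in I$, an element $X\in\fg_{\ge0}$ acts on $v_i$ by the scalar $\varpi_i(X^0)$, where $X^0$ is its component in $\fg^0$. By \eqref{cover}, the vector $\xi=e^{-V}v_i$ satisfies
\[
\frac{\p\xi}{\p t_j}=-e^{-V}(A_j)_{<0}v_i=-\Ld_j\xi+\varpi_i(A_j^0)\,\xi .
\]
So $e^{\Xi}\xi$ is a scalar series times $\xi(0)$. The coefficient of $v_i$ in $\xi$ is $1$, whence $\Phi_i=\tau_i\xi$ and $\p\log\tau_i/\p t_j=-\varpi_i(A_j^0)$.

By definition \cite[\S3.2]{LWZ}, $\om_j=-(d^\rs\mid A_j)/h^\rs$, where $(d^\rs\mid\al_i^\vee)=k_is_i/k_i^\vee$. This gives the formula for $\tau^\rs$. For $\rs=\one$ one has $Q=A_1^0+\om_1c$, which gives \eqref{theta}.

Next, the map
\begin{equation}\label{inj}
\fg_{<0}\ni X\mapsto(Xv_i)_{i\in I}
\end{equation}
is injective. Indeed, let $X\in\fg_{<0}$ be a nonzero vector of root $-\beta$, and choose $Y$ of root $\beta$ with $(X\mid Y)\ne0$. Then $YXv_i=(X\mid Y)(\varpi_i\mid\beta)v_i$, which is nonzero for some $i\in I$. The part of degree $-n$ of $e^{-V}v_i$ is $-V^{-n}v_i$ plus a polynomial in $V^{-1},\dots,V^{-n+1}$. Hence $V$ is recovered recursively.
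\end{prf}

\subsection{From Lax equations to the tau cover}\label{sec-lift}

We treat two cases in parallel:
\begin{itemize}
\item[(A)] $\nabla=-d=-z\p_z$ and $Z_x=Z-x\Ld_1$;
\item[(B)] $\nabla=\p_t$ and $Z_x=Z$.
\end{itemize}
In both cases $[\p_x+\Ld_1,\nabla+Z_x]=0$. Here and in Section~3 we compute modulo $c$.

Let $\sL=\p_x+\Ld_1+Q$ be the Lax operator of the hierarchy. The dressing lemma \cite[Lemma~3.1]{LWZ} provides differential polynomials $U=U(Q)\in\fg^{<0}$ and $H\in\mH\cap\fg^{<0}$ with $e^{-\ad_U}\sL=\p_x+\Ld_1+H$. Both \eqref{Lax} (case (A)) and the flow of Theorem~\ref{thm-flow} (case (B), see \cite[Definition~3.3]{LWZ}) have the form
\begin{equation}\label{LaxB}
[\sL,\nabla+B]=0,\qquad B\in\fg_{\ge0},\quad B-e^{\ad_U}Z_x\in\fg^{<0}.
\end{equation}
The next lemma is the argument of \cite[\S3.3]{LWZ} for these two operators.

\begin{lem}\label{lem-lift}
Let $Q$ be a holomorphic solution of \eqref{LaxB} in a disc (case (A)) or a bidisc (case (B)). There are functions $V\in\fg_{<0}$ and $N\in\mN$, with components holomorphic in the same domain, such that
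\[
e^{\ad_V}(\p_x+\Ld_1)=e^{-\ad_N}\sL,\qquad e^{\ad_V}(\nabla+Z_x)-\nabla\in\fg_{\ge0}.
\]
\end{lem}
\begin{prf}
We have $e^{-\ad_U}(\nabla+B)=\nabla+Z_x+K$ with $K\in\fg^{<0}$, and \eqref{LaxB} becomes
\[
K'+[\Ld_1+H,K]=\nabla H .
\]
If the $\fa^\perp$-part of $K$ were nonzero, its highest term would commute with $\Ld_1$, which is impossible. So $K\in\mH$ and $K'=\nabla H$. Hence there is $\Om\in\mH\cap\fg^{<0}$ with $\Om'=-H$ and $\nabla\Om=-K$: in case (A) we invert $\nabla$ on $\fg^{<0}$, and in case (B) we integrate a closed form. Then $e^Ue^\Om$ conjugates $\p_x+\Ld_1$ to $\sL$ and $\nabla+Z_x$ to $\nabla+B$. It remains to write $e^Ue^\Om=e^Ne^V$.
\end{prf}

The first identity of the lemma implies that $V$ solves the equation $j=1$ of \eqref{cover}. It also shows that the Lax operator attached to $V$ is gauge equivalent to $\sL$. So the formal solution of \eqref{cover} with the same value at the origin restricts on the $x$-axis to the Taylor series of the given solution.

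\section{Gevrey estimates for the dressing}

Fix an integer $\ka\ge1$, a number $0<\ve\le1$, and a norm on $\mG$ with $|[X,Y]|\le|X||Y|$. We consider series $F=\sum_{k\ge0}F_kz^{-k}$ with coefficients in $\C$, $\mG$ or $\mathrm{End}\,\mG$.

In case (A) the coefficients are constant, and we put $|f|_k=|f|$. In case (B) they are holomorphic near a disc $|t|\le\delta\le1$. There we use Nagumo norms, as is usual in singular perturbation theory (see \cite{CRSS}):
\[
|f|_k=\sup_{|t|<\delta}|f(t)|\,(\delta-|t|)^{k/\ka}.
\]
Cauchy's inequality on the circle of radius $(\delta-|t|)/(1+k/\ka)$ gives $|\p_tf|_{k+\ka}\le3(k+1)|f|_k$. Define
\[
\|F\|_n=\sum_{k\le n}\frac{|F_k|_k\,\ve^k}{(k!)^{1/\ka}},\qquad \|F\|=\sup_n\|F\|_n .
\]
These norms are submultiplicative. Since $(k+\ka)!/k!\ge(k+1)^\ka$, in both cases
\[
\|z^{-\ka}\nabla F\|_n\le3\ve^\ka\|F\|_n .
\]

Let $q\in\C[z]$ have degree at least $\ka$. Then $z^\ka/q$ is a convergent series in $z^{-1}$. So $\|z^\ka/q\|\le K_q$ for all $\ve\le1$, where $K_q$ is locally bounded on the set of polynomials of a given degree. Writing $X=-(z^\ka/q)\,z^{-\ka}(\nabla X+F)$, we get
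\begin{equation}\label{linear}
\nabla X+qX=-F\ \Longrightarrow\ \|X\|_n\le2K_q\|F\|_n,\qquad\text{provided }6K_q\ve^\ka\le1 .
\end{equation}

A multinomial coefficient with $m$ positive parts is at least $m!$. Hence, for series that are $O(z^{-1})$,
\[
\|F^{(1)}\cdots F^{(m)}\|\le(m!)^{-1/\ka}\,\|F^{(1)}\|\cdots\|F^{(m)}\| .
\]
So the exponential and logarithmic series both preserve finiteness of the norm. For $W\in\fg^{<0}$ it follows that $\|W\|<\infty$ if and only if $\|e^{\ad_W}\|<\infty$, and that the elements $e^W$ with $\|W\|<\infty$ form a group.

\begin{dfn}
An element $V\in\fg^{<0}$ is of class $(\ka,\ve)$ if $e^V=e^We^\Om$, where $\Om\in\mH\cap\fg^{<0}$ and $W\in\fg^{<0}$ has $\|W\|<\infty$.
\end{dfn}

\begin{prp}\label{prp-Gevrey}
Let $\ka=\ka(Z)\ge1$. Let $V\in\fg^{<0}$ have coefficients as in case (A) or (B), and assume that $e^{\ad_V}(\nabla+Z)-\nabla$ is a Laurent polynomial in $z$.
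\begin{itemize}
\item[(i)] The element $V$, taken at $t=0$ in case (B), is of class $(\ka,\ve)$ for some $\ve>0$.
\item[(ii)] In case (A) with $\ka=1$, the number $\ve$ can be chosen independently of $V$. One $\ve$ serves for all $Z-x\Ld_1$ with $x$ in a compact subset of $\C\setminus\{a_1\}$.
\end{itemize}
\end{prp}
\begin{prf}
Let $p=\deg Z$, and let $P$ be the sum of the terms of $V$ of degree at least $-p$. Solving degree by degree, we write $e^V=e^Pe^Xe^\Om$, where $X$ and $\Om$ are $O(z^{-p-1})$ and have coefficients in $\fa^\perp$ and $\fa$ respectively. Put $G=-\nabla\Om$ and define $R$ by
\begin{equation}\label{R}
e^{-\ad_P}e^{\ad_V}(\nabla+Z)=\nabla+Z+R=e^{\ad_X}(\nabla+Z+G).
\end{equation}
The right side shows that $R=O(z^{-1})$. The left side shows that $R$ is holomorphic for $z\ne0$, and for $|t|\le\delta$ in case (B). So the coefficients of $R$ are uniformly bounded, $\|R\|$ is finite, and $\|R\|\to0$ as $\ve\to0$.

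(i) Let $\psi(y)=y/(e^y-1)=\sum\psi_my^m$; one has $\psi_0=1$ and $|\psi_m|\le2^{-m}$. We have
\[
e^{\ad_X}(\nabla+Z)=\nabla+Z+\psi(\ad_X)^{-1}([X,Z]-\nabla X)
\]
and $\psi(y)e^y=\psi(-y)$. Therefore \eqref{R} is equivalent to
\[
[X,Z]-\nabla X+G=F,\qquad F:=\psi(\ad_X)R+\big(1-\psi(-\ad_X)\big)G .
\]
Thus $G$ is the $\fa$-part of $F$, and the root components satisfy $\nabla X_\gamma+q_\gamma X_\gamma=-F_\gamma$.

Put $S_n=\|X\|_n+\|G\|_n$. By \eqref{linear} there is $K\ge1$ such that $S_n\le K\|F\|_n$ for all $n$ and all small $\ve$. Since $X$, $G$ and $R$ are $O(z^{-1})$, the norm $\|F\|_n$ involves only coefficients of $X$ and $G$ of index less than $n$. If $S_{n-1}\le1$, we obtain
\[
S_n\le K\left(2\|R\|+S_{n-1}^2\right).
\]
Choose $\ve$ so small that $\|R\|\le1/(8K^2)$. As $S_0=0$, induction gives $S_n\le1/(2K)$ for all $n$. Hence $\|X\|<\infty$, and we take $e^W=e^Pe^X$. In case (B), evaluation at $t=0$ only replaces $\ve$ by $\ve\delta^{1/\ka}$.

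(ii) By \eqref{R}, the series $Y=e^{-\ad_P}e^{\ad_V}=1+O(z^{-1})$ satisfies the linear equation
\[
\nabla Y+[\ad_Z,Y]=-F,\qquad F:=\ad_R\,Y .
\]
In a basis of $\mG$ that diagonalizes $\fa$, it reads $\nabla Y_{ab}+q_{ab}Y_{ab}=-F_{ab}$. The $q_{ab}$ are polynomials without constant term. Fix $\ve$ so that \eqref{linear} applies to all nonzero $q_{ab}$. This choice does not involve $V$. When $Z$ is replaced by $Z-x\Ld_1$, the degree of each $q_{ab}$ is constant for $x\ne a_1$, so the choice is uniform on compact sets.

If $q_{ab}=0$, then $\|Y_{ab}-\delta_{ab}\|_n\le\|F_{ab}\|_n$, because $\nabla z^{-k}=kz^{-k}$. Altogether $\|Y-1\|_n\le K\|F\|_n$ for some $K$. Since $\binom{k+l}{k}\ge l+1$ for $k\ge1$, we have for every $m$
\[
\|F\|_n\le\|\ad_R\|\Big(\|Y\|_m+\frac{\|Y\|_n}{m+1}\Big).
\]
Taking $m+1\ge2K\|\ad_R\|$, we see that $\|Y\|_n$ is bounded in $n$. Hence $\|V\|<\infty$.
\end{prf}

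\section{Convergence and growth of tau functions}

The goal of this section is the following statement, from which Theorems~\ref{thm-main} and \ref{thm-flow} follow quickly.

\begin{prp}\label{prp-conv}
Let $V(0)\in\fg_{<0}$ be of class $(\ka,\ve)$, and let $i\in I$.
\begin{itemize}
\item[(i)] If $\ka\ge2$, every component of $\Phi_i$, restricted to $\{t_j=0\mid j\ge\ka\}$, is entire and satisfies an estimate \eqref{bound}.
\item[(ii)] If $\ka=1$, every component of $\Phi_i$, restricted to the $x$-axis, converges for $|x|<\ve/C_*$, where $C_*$ depends only on $\fg$.
\end{itemize}
\end{prp}

\subsection{A weighted wedge representation}

Choose a basis $\sB$ of $\bar\fg$ that consists of root vectors and of a basis of $\bar\fg^0$, and is stable under multiplication by $z^{\pm rh}$. It has at most $D=\dim\mG$ elements of each principal degree. For homogeneous $X=z^nX_0$ put $|X|=|X_0|$. By periodicity there is $C_0$ such that the absolute values of the entries in any row or column of the matrix of $\ad_X$ have sum at most $C_0|X|$.

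Let $\sB^{\ge0}$ be the set of basis vectors of nonnegative degree. Let $\mathcal{F}$ be spanned by the semi-infinite wedges $|T\rangle=\bigwedge_{b\in T}b$, where $T\subset\sB$ has finite symmetric difference with $\sB^{\ge0}$. A homogeneous element $X$ of nonzero degree acts on $\mathcal{F}$ by the finite sum
\begin{equation}\label{wedge}
X|T\rangle=\sum_{b\in T,\ b'\notin T}\pm(\ad_X)_{b'b}\,\big|T\cup\{b'\}\setminus\{b\}\big\rangle .
\end{equation}
This is the wedge representation of Kac and Peterson \cite{KP}. It is a projective representation of $\bar\fg$, in which $\bar\fg^0$ acts diagonally and the cocycle pairs only opposite root spaces. So the operators $e_i$, $f_i$ and $[e_i,f_i]$ satisfy the defining relations of $\fg$, and $\mathcal{F}$ is a $\fg$-module.

\begin{lem}\label{lem-hw}
For each $i$ there are a set $T_i$ and a positive integer $N_i$ such that $|T_i\rangle$ is a highest weight vector of weight $N_i\varpi_i$.
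\end{lem}
\begin{prf}
Let $\mathfrak{l}_i\subset\bar\fg$ be the finite-dimensional subalgebra generated by $\bar\fg^0$ and the $e_j,f_j$ with $j\ne i$. Let $T_i\subset\sB$ be the basis of the parabolic subalgebra $\mathfrak{l}_i+\bar\fg^{\ge0}$. This subalgebra is stable under all $\ad_{e_j}$, and under $\ad_{f_j}$ for $j\ne i$. So these generators kill $|T_i\rangle$.

By \eqref{wedge}, $\al_i^\vee|T_i\rangle=e_if_i|T_i\rangle=N_i|T_i\rangle$, where $N_i$ is the trace of $\ad_{e_i}\ad_{f_i}$ on $\mathfrak{l}_i$. By the representation theory of $\mathfrak{sl}_2$, the eigenvalues of this operator are nonnegative integers. The vector $\al_i^\vee$ has eigenvalue $2$, so $N_i>0$.
\end{prf}

We call the elements $b$ of the symmetric difference of $T$ and $\sB^{\ge0}$ the \emph{excitations} of $T$, and $\epsilon(b)=|\deg b|$ their \emph{energies}. With sum and product over the excitations, put
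\[
E(T)=\sum_b\epsilon(b),\qquad \Pi(T)=\prod_b\epsilon(b)!\,.
\]
The span $\mathcal{F}_E$ of the $|T\rangle$ with $E(T)=E$ has finite dimension, and $\fg^n$ maps $\mathcal{F}_E$ to $\mathcal{F}_{E-n}$. At most $2D(\sqrt E+1)$ excitations have energy at most $\sqrt E$, and at most $\sqrt E$ have larger energy. So their number $k(T)$ satisfies
\begin{equation}\label{Pauli}
k(T)\le(4D+1)\sqrt{E(T)+1}.
\end{equation}
This square root is the origin of the factor $2$ in \eqref{bound}. We use the norm
\[
\Big\|\sum_Tc_T|T\rangle\Big\|_{\mathcal F}=\sum_T|c_T|\,\Pi(T)^{-1/\ka}.
\]

\begin{lem}\label{lem-est}
There is $C_1\ge1$, depending only on $\fg$ and $\ka$, such that for all $\xi\in\mathcal{F}_E$
\begin{align}
\|X\xi\|_{\mathcal F}&\le C_1\frac{4^n|X|}{(n!)^{1/\ka}}\,(E+1)^{1/2}\,\|\xi\|_{\mathcal F}, && X\in\fg^{-n},\ n\ge1, \label{est1}\\
\|\Ld_j\xi\|_{\mathcal F}&\le C_1\,(E+1)^{\frac{\ka+j}{2\ka}}\,\|\xi\|_{\mathcal F}, && j\in J_+,\ j\le\ka . \label{est2}
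\end{align}
\end{lem}
\begin{prf}
It suffices to take $\xi=|T\rangle$. For $X$ of degree $m\ne0$, the terms $|T'\rangle$ of \eqref{wedge} are of two kinds.

In the first kind, $b$ and $b'$ are both inside or both outside $\sB^{\ge0}$. Then one excitation, of energy $\epsilon$, is replaced by one of energy $\epsilon-m$. For a given excitation, the absolute values of the coefficients have sum at most $C_0|X|$.

In the second kind, exactly one of $b,b'$ lies in $\sB^{\ge0}$. Then two excitations of total energy $|m|$ are created (if $m<0$) or removed (if $m>0$). The absolute values of all these coefficients have sum at most $D|m|C_0|X|$.

For $m=-n$, the ratio $\Pi(T)/\Pi(T')$ equals $\epsilon!/(\epsilon+n)!\le1/n!$ in the first kind, and is at most $2^n/n!$ in the second. Hence
\[
\|X\xi\|_{\mathcal F}\le C_0|X|\,(n!)^{-1/\ka}\big(k(T)+Dn2^n\big)\|\xi\|_{\mathcal F},
\]
and \eqref{est1} follows from \eqref{Pauli}.

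For $m=j$, the ratio is at most $\epsilon^j$ in the first kind and at most $j!$ in the second. H\"older's inequality gives
\[
\sum_b\epsilon(b)^{j/\ka}\le k(T)^{1-j/\ka}E^{j/\ka},
\]
and \eqref{est2} follows from \eqref{Pauli} as well.
\end{prf}

\subsection{Proof of Proposition~\ref{prp-conv}}

We keep only the times $t_j$ with $j<\ka$ if $\ka\ge2$, and only $t_1$ if $\ka=1$. Write $e^{V(0)}=e^We^\Om$ with $\|W\|<\infty$. The Heisenberg relations give $e^{-\Xi}e^{-\Om}=e^{l(\bt)}e^{-\Om}e^{-\Xi}$ with a linear function $l$. Each component of $e^{-\Om}\xi$ is a finite linear combination of components of $\xi$. So it is enough to prove the proposition for
\[
\Phi=e^{-\Xi}e^{-W}v_i .
\]

\emph{Step 1: the estimate in $\mathcal{F}$.} Let $\xi_E$ be the part of $e^{-W}|T_i\rangle$ in $\mathcal{F}_E$. We expand the exponential and apply \eqref{est1} to each factor. All intermediate energies are at most $E$, so
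\[
\|\xi_E\|_{\mathcal F}\le(4/\ve)^E\sum_{m\ge0}\frac{\big(C_1\sqrt{E+1}\,\|W\|\big)^m}{m!}
=(4/\ve)^E\,e^{C_1\|W\|\sqrt{E+1}} .
\]
Fix $T$. Let $c_{\mathbf n}$ be the coefficient of $\prod_jt_j^{n_j}\,|T\rangle$ in $e^{-\Xi}e^{-W}|T_i\rangle$, and put $E=E(T)+\sum jn_j$. By \eqref{est2},
\[
|c_{\mathbf n}|\le\Pi(T)^{1/\ka}\,\|\xi_E\|_{\mathcal F}\prod_j\frac{C_1^{n_j}(E+1)^{n_j(\ka+j)/2\ka}}{n_j!}.
\]
We now use $(E+1)^n\le e^{E+1}n!$ and $e^{C_1\|W\|\sqrt{E+1}}=O(2^E)$. This gives
\begin{equation}\label{coef}
|c_{\mathbf n}|\le A\prod_j\frac{(C_*/\ve)^{jn_j}}{(n_j!)^{(\ka-j)/2\ka}} .
\end{equation}
The constant $A$ depends on $T$, $W$ and $\ve$, whereas $C_*$ depends only on $\fg$ and $\ka$.

For $\ka=1$, \eqref{coef} gives convergence in the disc $|x|<\ve/C_*$. For $\eta>0$ and $y\ge0$ we have $(2y)^n/(n!)^\eta\le\exp(\eta(2y)^{1/\eta})$, and hence
\[
\sum_{n\ge0}\frac{y^n}{(n!)^\eta}\le2\exp\big(\eta(2y)^{1/\eta}\big).
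\]
So for $\ka\ge2$ the series is entire and satisfies \eqref{bound}. Let $\mathbb{D}$ denote the above disc if $\ka=1$, and the whole space if $\ka\ge2$.

\emph{Step 2: a tensor power of $\Phi$.} Put $N=N_i$. By complete reducibility, $v_i^{\otimes N}$ generates an irreducible submodule of $L(\varpi_i)^{\otimes N}$. By Lemma~\ref{lem-hw}, this submodule is a graded quotient of the module generated by $|T_i\rangle$. The quotient map sends $e^{-\Xi}e^{-W}|T_i\rangle$ to $\Phi^{\otimes N}$.

Let $\phi_a$ be the components of $\Phi$. Each product $\phi_{b_1}\cdots\phi_{b_N}$ is then a finite linear combination of the series of Step~1. It is therefore the Taylor series of a function $\Psi_{b_1\dots b_N}$ holomorphic on $\mathbb{D}$, which satisfies \eqref{bound} if $\ka\ge2$.

\emph{Step 3: extraction of the root.} By analytic continuation, the tensor $\Psi$ satisfies on $\mathbb{D}$
\[
\frac{\p\Psi}{\p t_j}=-\Ld_j\Psi,\qquad
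\Psi_{b_1\dots b_N}^N=\prod_{k}\Psi_{b_k\dots b_k},\qquad
\prod_k\Psi_{a\dots ab_k}=\Psi_{a\dots a}^{N-1}\,\Psi_{b_1\dots b_N}.
\]
Each component of $\Ld_j\Psi$ involves finitely many components of $\Psi$. If $\Psi$ vanished at a point, so would all its derivatives, contradicting $\Psi(0)\ne0$. By the second identity, at each point some $\Psi_{a\dots a}$ is nonzero.

Near that point choose a holomorphic $N$-th root $f$ of $\Psi_{a\dots a}$. By the third identity, the vector with components $\Psi_{a\dots ab}/f^{N-1}$ is a holomorphic tensor $N$-th root of $\Psi$. Two such roots differ by an $N$-th root of unity. As $\mathbb{D}$ is simply connected, there is a global root, and we normalize it to equal $\Phi(0)$ at the origin. Its Taylor series is $\Phi$. Finally $|\phi_a|^N=|\Psi_{a\dots a}|$ gives \eqref{bound}. The proposition is proved. \hfill$\Box$

\subsection{Proofs of Theorems~\ref{thm-main} and \ref{thm-flow}}

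\emph{Theorem~\ref{thm-main}(i).} Elements of $\fg_{\ge0}$ are Laurent polynomials in $z$. So \eqref{sim} at $\bt=0$ and Proposition~\ref{prp-Gevrey}(i) show that $V(0)$ is of class $(\ka,\ve)$ for some $\ve$. Proposition~\ref{prp-conv}(i) gives \eqref{bound} for all components of the $\Phi_i$. By Lemma~\ref{lem-Phi}, the functions $u_1,\dots,u_\ell$ and $\om_j$ are polynomials in the components of the $\Phi_i/\tau_i$. On the $x$-axis they are therefore quotients of entire functions bounded by $C\exp(C|x|^{2\ka/(\ka-1)})$. This implies \eqref{Nev}.

\emph{Theorem~\ref{thm-main}(ii).} By the same two propositions, the $\Phi_i(x)$ are holomorphic in a disc around $0$. Consider a path in $\C\setminus\{a_1\}$ that starts at $0$, and a compact neighbourhood of it in $\C\setminus\{a_1\}$. Choose $\ve$ for this neighbourhood as in Proposition~\ref{prp-Gevrey}(ii).

Suppose that the $\Phi_i$ have been continued along an initial part of the path. Away from the isolated zeros of the $\tau_i$, define $V(x)$ by the polynomials of Lemma~\ref{lem-Phi}. The identities
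\[
\Phi_i'=-\Ld_1\Phi_i,\qquad \Phi_i=\tau_ie^{-V}v_i,\qquad \big(e^{\ad_V}(-d+Z-x\Ld_1)+d\big)_{<0}=0
\]
persist, since each of their components involves finitely many functions. At a point $x_1$ where no $\tau_i$ vanishes, the Taylor series of $\Phi_i$ is thus
\[
\tau_i(x_1)\,e^{-(x-x_1)\Ld_1}e^{-V(x_1)}v_i ,
\]
and $V(x_1)$ is of class $(1,\ve)$. This series converges for $|x-x_1|<\ve/C_*$. The radius does not depend on $x_1$, and such points $x_1$ are dense. So we reach the end of the path in finitely many steps. The monodromy theorem and Lemma~\ref{lem-Phi} complete the proof.

\emph{Theorem~\ref{thm-main}(iii).} Moving the base point from $x_0$ to $0$ replaces $Z$ by $Z-x_0\Ld_1$. Its level is $\ka$ if $\ka\ge2$, and is $1$ if $\ka\le1$ and $x_0\ne a_1$. Lemma~\ref{lem-lift} in case (A) gives a formal solution of \eqref{cover} that extends the germ and satisfies \eqref{sim} at $\bt=0$, hence for all $\bt$. Now apply (i) or (ii).

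\emph{Theorem~\ref{thm-flow}.} Take $V(x,t)$ from Lemma~\ref{lem-lift} in case (B). Proposition~\ref{prp-Gevrey}(i), applied to $V(0,t)$, shows that $V(0,0)$ is of class $(\ka,\ve)$. This is all that was used in the proof of Theorem~\ref{thm-main}(i). \hfill$\Box$

\section{Zeros of tau functions and the affine Weyl group}

In this section we prove Theorem~\ref{thm-zero}. We use the quadratic equations of the highest weight orbit, due to Peterson and Kac \cite{PK}.

Let $\varpi$ be a dominant integral weight. Put $\mathcal{C}=\sum_aX_a\otimes X^a$, where $\{X_a\}$ and $\{X^a\}$ are dual bases of $\fg\oplus\C d$ compatible with the root decomposition. The operator $\mathcal{C}$ acts on each graded piece of $L(\varpi)\otimes L(\varpi)$ and commutes with $\fg$ \cite[Chapter~2]{Kac}. Consider the equation
\begin{equation}\label{Plucker}
\mathcal{C}(\xi\otimes\xi)=(\varpi\mid\varpi)\,\xi\otimes\xi .
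\end{equation}
The highest weight vector solves it, and exponentials of elements of $\fg$ preserve it whenever they are defined. In particular the extremal vectors $v_{w\varpi}$, $w\in\mathcal{W}$, solve it. For $\xi\ne0$ in the completed module, let $\xi^{\rm top}$ be its nonzero homogeneous part of highest degree.

\begin{lem}\label{lem-top}
(i) If $\xi\ne0$ satisfies \eqref{Plucker}, then $\xi^{\rm top}$ is a multiple of $v_{w\varpi}$ for some $w\in\mathcal{W}$.

(ii) If $m=\hgt(\varpi-w\varpi)$, then $\Ld_1^m\,v_{w\varpi}\ne0$.
\end{lem}
\begin{prf}
(i) Let $\mu$ and $\mu'$ be weights that occur in $\xi^{\rm top}$, and take the part of \eqref{Plucker} of weight $(\mu,\mu')$. A root $\beta$ could contribute only through $\xi_{\mu-\beta}\otimes\xi_{\mu'+\beta}$. One of these two factors has higher degree than $\xi^{\rm top}$, so it vanishes. Hence $(\mu\mid\mu')=(\varpi\mid\varpi)$. By \cite[Proposition~11.4(a)]{Kac}, two weights of $L(\varpi)$ satisfy this equality only if $\mu=\mu'\in\mathcal{W}\varpi$. Extremal weights have multiplicity one, so (i) follows.

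(ii) Let $n$ be maximal with $y=\Ld_1^nv_{w\varpi}\ne0$. Then $y/n!$ is the top part of $e^{\Ld_1}v_{w\varpi}$, so $y$ is a weight vector by (i). The vectors $e_jy$ have distinct weights and their sum is zero. So $y$ is a highest weight vector, and $n=m$.
\end{prf}

Now let $\varpi=\sum_{i\in I}\varpi_i$ and $\Phi(x)=\bigotimes_{i\in I}\Phi_i(x)$. Near $x=0$, \eqref{PhiV} shows that $\Phi$ lies in the completion of $L(\varpi)\subset\bigotimes L(\varpi_i)$ and satisfies \eqref{Plucker}. Both properties extend to the whole domain by analytic continuation. Also $\Phi(x_1)\ne0$, because $\Phi'=-\Ld_1\Phi$.

By Lemma~\ref{lem-top}(i), $\Phi(x_1)^{\rm top}$ is a multiple of $v_{w\varpi}=\bigotimes v_{w\varpi_i}$ for some $w$. So $\Phi_i(x_1)^{\rm top}$ is a nonzero multiple of $v_{w\varpi_i}$, and its degree is $-m_i$ with $m_i=\hgt(\varpi_i-w\varpi_i)$. The derivative $\tau_i^{(n)}(x_1)$ is the coefficient of $v_i$ in $(-\Ld_1)^n\Phi_i(x_1)$. It vanishes for $n<m_i$, and it is nonzero for $n=m_i$ by Lemma~\ref{lem-top}(ii). This proves the first assertion.

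Let $\rs=\one$. The weight $\al_j-\sum_ia_{ij}\varpi_i$ vanishes on all coroots, so it is fixed by $\mathcal{W}$. By \eqref{theta}, the function $\theta_j$ has at most a simple pole at $x_1$, with residue
\[
-\sum_ia_{ij}m_i=-\hgt(\al_j-w\al_j)=\hgt(w\al_j)-1 .
\]

Finally, assume \eqref{sim}. Together with \eqref{PhiV} it shows that $(-d+Z-x\Ld_1)\Phi(x)$ is proportional to $\Phi(x)$ near $0$, hence everywhere. The highest homogeneous part of $Z-x_1\Ld_1$ must therefore kill $\Phi(x_1)^{\rm top}$. So each of its root components $X_\beta$ kills $v_{w\varpi}$. Acting by $w^{-1}$, we obtain a nonzero vector of root $w^{-1}\beta$ that kills $\bigotimes v_i$. Since \eqref{inj} is injective, $w^{-1}\beta>0$. The theorem is proved. \hfill$\Box$

\section{Sharpness and examples}

\subsection{Solutions of the string equation}

\begin{prp}\label{prp-sharp}
Let $\fg$ be untwisted, $\rs=(1,0,\dots,0)$, and $Z=h\Ld_p$ with $p>h$ prime to $h$, so that $\ka=p$. There is a solution of \eqref{cover} and \eqref{sim} for which an estimate
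\[
|\tau_0(\bt)|\le C\exp\Big(C\sum_{j<p}|t_j|^{\frac{\eta}{p-j}}\Big)
\]
on $\{t_j=0\mid j\ge p\}$, with $\eta>0$, holds only if $\eta\ge2p$.
\end{prp}
\begin{prf}
We use the Virasoro generators $d_k^\rs$, $d_k^\one$ and the symmetries $\p/\p\beta_k$ of \cite[\S4]{LWZ}. Modulo $c$ one has
\[
d_0^\one=-d/h,\quad d_0^\rs-d_0^\one\in\fg^0,\quad d_{-1}^\rs=z^{-h}d_0^\rs,\quad d_{-1}^\one=z^{-h}d_0^\one,\quad \Ld_{p-h}=z^{-h}\Ld_p .
\]
There is $\tilde V\in\fg^{<0}$ with $e^{\ad_{\tilde V}}(d_0^\one+\Ld_p)=d_0^\rs+\Ld_p$. To see this, remove the discrepancy degree by degree. Its $\fa^\perp$-part in degree $-n\le0$ is removed by an element of degree $-n-p$, since $\ld_p$ is regular. Its $\fa$-part occurs only for $n>0$, and is removed by an element of $\mH$ of degree $-n$.

Multiply the relation by $z^{-h}$, and write $e^{\tilde V}=e^Ne^{V(0)}$. Since $N$ commutes with $d_k^\rs$, the conditions
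\[
\big(e^{\ad_V}e^{-\ad_\Xi}(d_k^\one+\Ld_{p+kh})-d_k^\rs\big)_{<0}=0,\qquad k=0,-1,
\]
hold at $\bt=0$. They hold for all $\bt$ by \eqref{prop}, because $d_0^\rs$ and $d_{-1}^\rs$ normalize $\fg_{\ge0}$. For $k=0$ this is \eqref{sim}. For $k=-1$ it says that $\p/\p\beta_{-1}-\p/\p t_{p-h}$ annihilates $V$, and hence all $\om_j$. Here $\tau^\rs=\tau_0$ up to a constant factor. By \cite[Proposition~4.3 and Theorem~4.4]{LWZ}, on $\{t_j=0\mid j\ge p\}$ we get
\[
\mathcal{D}\tau_0=(\mu-P)\,\tau_0,\qquad
\mathcal{D}=\sum_{j+h<p}\frac{j+h}{h}\,t_{j+h}\frac{\p}{\p t_j}-\frac{\p}{\p t_{p-h}},\qquad
P=\frac1{2h}\sum_{i+j=h}ij\,t_it_j ,
\]
with a constant $\mu$.

Give $t_j$ the weight $p-j$. Then $\mathcal{D}$ lowers weights by $h$, and $P\ne0$ has weight $2p-h$. The flow $F_\beta$ of $\mathcal{D}$ is therefore polynomial, and it is homogeneous when $\beta$ has weight $h$. Integrating along it, we obtain
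\[
\tau_0(F_\beta\bt)=\tau_0(\bt)\,e^{\mu\beta-G(\bt,\beta)},\qquad G(\bt,\beta)=\int_0^\beta P(F_{\beta'}\bt)\,\mathrm{d}\beta' ,
\]
where $G$ is a nonzero polynomial of weight $2p$. Fix $(\bt,\beta)$ with $G(\bt,\beta)\ne0$, and put $y\cdot\bt=(y^{p-j}t_j)_j$. Then
\[
\frac{\tau_0(y\cdot F_\beta\bt)}{\tau_0(y\cdot\bt)}=\exp\left(\mu\beta y^h-G(\bt,\beta)\,y^{2p}\right).
\]
Under the assumed estimate, the left side is a quotient of nonzero entire functions of $y$ of order at most $\eta$. The right side has order $2p$. Hence $\eta\ge2p$.
\end{prf}

\subsection{Proof of Corollary~\ref{cor-A1}}

For $\fg=A_1^{(1)}$ and $\rs=(1,0)$ the hierarchy is the KdV hierarchy, with $u=2(\log\tau_0)''$ \cite[\S3.5]{LWZ}. Here $\ka(\Ld_p)=p$ for all odd $p$. Part (i) is the case $p=3$ of Theorem~\ref{thm-flow}. The solution $u=2x/(2-3t)$ has $\tau_0=e^{x^3/12}$ at $t=0$, so the exponent $3$ is optimal.

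For (ii), let $\mathcal{R}_n[u]$ be the Lenard polynomials. They are homogeneous of weight $2n$ when $u$ has weight $2$ and $\p_x$ has weight $1$, and they are defined by
\[
\mathcal{R}_0=1,\qquad \p_x\mathcal{R}_{n+1}=(\p_x^3+4u\p_x+2u')\mathcal{R}_n .
\]
Up to a constant factor, the flow $\p/\p t_{2n+1}$ is $u_t=\p_x\mathcal{R}_{n+1}$. The equation of order $2\nu$ in the first Painlev\'e hierarchy is $\mathcal{R}_{\nu+1}[u]+4x=0$; for $\nu=1$ and $u=-2w$ it reads $w''=6w^2+x$.

Any local solution of this equation satisfies $\p_x\mathcal{R}_{\nu+2}=-8(2u+xu')$. Put $p=2\nu+3$, and let $g(t)$ solve $\dot g=-8g^{p+1}$, $g(0)=1$. By homogeneity, $g^2u(gx)$ is a local holomorphic solution of $u_t=\p_x\mathcal{R}_{\nu+2}$. By Theorem~\ref{thm-flow}, $u$ is meromorphic on $\C$ and
\[
T(\varrho,u)=O\big(\varrho^{\frac{2\nu+3}{\nu+1}}\big).
\]
Shimomura \cite{Sh2} proved that the counting function of the poles of any meromorphic solution satisfies
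\[
\limsup_{\varrho\to\infty}\frac{\log N(\varrho,u)}{\log\varrho}\ge\frac{2\nu+3}{\nu+1}.
\]
The two estimates together give (ii). \hfill$\Box$

\subsection{Examples}

\begin{exa}
We apply Lemma~\ref{lem-level} and Theorem~\ref{thm-main} to the reductions with $b_j=\delta_{jp}$. The table includes all those written out in \cite[\S5]{LWZ}.
\begin{center}
\begin{tabular}{llll}
\hline
$\fg$ & $p$ & equation & solutions\\
\hline
$A_1^{(1)}$ & $2n+1$ & P2 and P34 hierarchies & order $\le(2n+1)/n$\\
$A_{2n}^{(1)}$ & $2$ & Noumi-Yamada systems, P4 for $n=1$ & order $\le4$\\
$A_2^{(2)}$ & $7$ & \cite[Example~5.4]{LWZ} & order $\le7/3$\\
$A_3^{(1)}$, $C_2^{(1)}$ & $3$ & \cite[Examples~5.8, 5.9]{LWZ} & order $\le3$\\
$A_{2n+1}^{(1)}$ & $2$ & Noumi-Yamada systems, P5 for $n=1$ & $(*)$\\
$D_4^{(1)}$ & $3$ & \cite[Example~5.10]{LWZ} & $(*)$\\
\hline
\end{tabular}
\end{center}
Here $n\ge1$. In the first four rows all solutions are meromorphic on $\C$. In the rows marked $(*)$ they are meromorphic on the universal cover of $\C\setminus\{0\}$.
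\end{exa}

\begin{exa}
The point $a_1$ in Theorem~\ref{thm-main}(ii) can be a branch point. For $\fg=A_1^{(1)}$, $\rs=(1,0)$ and $Z=2\Ld_1$, the solution is the Brezin-Gross-Witten tau function. On the $x$-axis it equals $(1-x/2)^{-1/8}$ \cite[\S4.3]{LWZ}.
\end{exa}

\begin{exa}
Let $\fg=A_1^{(1)}$, $\rs=\one$ and $\deg Z=2n+1\ge3$. Both roots of height $2n+1$ occur in $\Ld_{2n+1}$. If $w$ has length $m$, the positive roots made negative by $w^{-1}$ have heights $1,3,\dots,2m-1$. So Theorem~\ref{thm-zero} forces $m\le n$. At a pole, the two tau functions vanish to the orders $m(m+1)/2$ and $m(m-1)/2$. The solution $\theta_1/2$ of the $n$-th equation of the P2 hierarchy has residue $\pm m$ there.
\end{exa}

\section{Concluding remarks}

We have shown that the formal similarity solutions of \cite{LWZ} of positive level come from global analytic functions, and that their growth is controlled by the level alone when $\ka\ge2$. Three questions are not settled here.

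First, \eqref{Nev} is only an upper bound for an individual solution. It is attained by all solutions of the first Painlev\'e hierarchy, but not, for instance, by the rational solutions of P2. We expect it to be attained by generic solutions when the leading coefficient of $Z$ is regular, but we have no proof.

Second, for $\ka\le1$ we say nothing about the behaviour at the fixed point $x=a_1$. This includes the convergence of formal solutions based at that point, which is the case $\ka=0$.

Third, we have considered only the principal Heisenberg subalgebra. The similarity reductions attached to other Heisenberg subalgebras \cite{dGHM} require a separate treatment, in particular because Lemma~\ref{lem-top} uses the principal gradation.

\begin{thebibliography}{99}

\bibitem{AvM} M. Adler \& P. van Moerbeke. `Birkhoff strata, B\"acklund transformations, and regularization of isospectral operators', {\em Adv. Math.} 108 (1994) 140--204.

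\bibitem{CRSS} M. Canalis-Durand, J.-P. Ramis, R. Sch\"afke \& Y. Sibuya. `Gevrey solutions of singularly perturbed differential equations', {\em J. Reine Angew. Math.} 518 (2000) 95--129.

\bibitem{Do1} A. V. Domrin. `Meromorphic extension of solutions of soliton equations', {\em Izv. Math.} 74 (2010) 461--480.

\bibitem{Do2} A. V. Domrin. `On holomorphic solutions of equations of Korteweg-de Vries type', {\em Trans. Moscow Math. Soc.} 73 (2012) 193--206.

\bibitem{Do3} A. V. Domrin. `Tau functions of solutions of soliton equations', {\em Izv. Ross. Akad. Nauk Ser. Mat.} 85:3 (2021) 30--51.

\bibitem{DSS1} A. V. Domrin, B. I. Suleimanov \& M. A. Shumkin. `Global meromorphy of solutions of the Painlev\'e equations and their hierarchies', {\em Proc. Steklov Inst. Math.} 311 (2020) 98--113.

\bibitem{DSS2} A. V. Domrin, M. A. Shumkin \& B. I. Suleimanov. `Meromorphy of solutions for a wide class of ordinary differential equations of Painlev\'e type', {\em J. Math. Phys.} 63 (2022); arXiv:2110.09858.

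\bibitem{DS} V. G. Drinfeld \& V. V. Sokolov. `Lie algebras and equations of Korteweg-de Vries type', {\em Current problems in mathematics} 24 (VINITI, Moscow, 1984) 81--180.

\bibitem{Fr} E. Frenkel. `Opers on the projective line, flag manifolds and Bethe Ansatz', {\em Mosc. Math. J.} 4 (2004) 655--705.

\bibitem{dGHM} M. F. de Groot, T. J. Hollowood \& J. L. Miramontes. `Generalized Drinfeld-Sokolov hierarchies', {\em Comm. Math. Phys.} 145 (1992) 57--84.

\bibitem{HM} T. J. Hollowood \& J. L. Miramontes. `Tau-functions and generalized integrable hierarchies', {\em Comm. Math. Phys.} 157 (1993) 99--117.

\bibitem{Kac} V. G. Kac. {\em Infinite-dimensional Lie Algebras}, third edition (Cambridge University Press, 1990).

\bibitem{KP} V. G. Kac \& D. H. Peterson. `Spin and wedge representations of infinite-dimensional Lie algebras and groups', {\em Proc. Natl. Acad. Sci. USA} 78 (1981) 3308--3312.

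\bibitem{KW} V. G. Kac \& M. Wakimoto. `Exceptional hierarchies of soliton equations', {\em Proc. Sympos. Pure Math.} 49, Part 1 (1989) 191--237.

\bibitem{LWZ} S.-Q. Liu, C.-Z. Wu \& Y. Zhang. `Virasoro constraints for Drinfeld-Sokolov hierarchies and equations of Painlev\'e type', {\em J. London Math. Soc.} 106 (2022); arXiv:1908.06707. Statement numbers refer to the arXiv version.

\bibitem{Ma} B. Malgrange. `Sur les d\'eformations isomonodromiques. II. Singularit\'es irr\'eguli\`eres', {\em Progr. Math.} 37 (Birkh\"auser, 1983) 427--438.

\bibitem{Mi} T. Miwa. `Painlev\'e property of monodromy preserving deformation equations and the analyticity of $\tau$ functions', {\em Publ. Res. Inst. Math. Sci.} 17 (1981) 703--721.

\bibitem{NY} M. Noumi \& Y. Yamada. `Higher order Painlev\'e equations of type $A_l^{(1)}$', {\em Funkcial. Ekvac.} 41 (1998) 483--503.

\bibitem{PK} D. H. Peterson \& V. G. Kac. `Infinite flag varieties and conjugacy theorems', {\em Proc. Natl. Acad. Sci. USA} 80 (1983) 1778--1782.

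\bibitem{Sa} Y. Sasaki. `Lower estimates of growth order for the second Painlev\'e transcendents of higher order', {\em RIMS K\^oky\^uroku Bessatsu} B10 (2008) 191--203.

\bibitem{SW} G. Segal \& G. Wilson. `Loop groups and equations of KdV type', {\em Publ. Math. IH\'ES} 61 (1985) 5--65.

\bibitem{Sh1} S. Shimomura. `Growth of the first, the second and the fourth Painlev\'e transcendents', {\em Math. Proc. Cambridge Philos. Soc.} 134 (2003) 259--269.

\bibitem{Sh2} S. Shimomura. `Poles and $\alpha$-points of meromorphic solutions of the first Painlev\'e hierarchy', {\em Publ. Res. Inst. Math. Sci.} 40 (2004) 471--485.

\bibitem{St} N. Steinmetz. `Value distribution of the Painlev\'e transcendents', {\em Israel J. Math.} 128 (2002) 29--52.

\end{thebibliography}
\end{document}
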